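\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amscd}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}[Theorem]{Claim}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\Lift}{\mathsf{Lift}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Mod}{\operatorname{Mod}}
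\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\THH}{\operatorname{THH}}

\begin{document}

\title{Spectral lifts of Calabi--Yau varieties and hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In homotopy theory the ring $\ZZ$ is not the initial base. It receives maps from the sphere spectrum $\Sph$, from complex cobordism $\MU$ and from connective $K$-theory $\ku$. One can therefore ask whether a dg category over $\ZZ$ is defined over one of these deeper bases. The answer has arithmetic consequences. Lifts to the sphere force the noncommutative Hodge-to-de Rham spectral sequence to degenerate modulo $p$ \cite{KKM}, \cite{Ma}, and in a range of dimensions so do lifts to truncated Brown--Peterson spectra \cite{Dev}. Spherical lifts also enter Rezchikov's computation of the $p$-curvature of the Getzler--Gauss--Manin connection \cite{Re}. The general existence results, as in \cite{KKM} and \cite{Re}, give a lift only after finitely many primes have been inverted.

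The purpose of this paper is to decide what happens at the remaining primes in two cases: Calabi--Yau varieties over $\MU$, and hypersurfaces over the sphere. Let us first make the problem precise. Let $R$ be a connective $E_\infty$-ring, put $A=\pi_0R$, and let $X$ be a smooth proper scheme over $A$. We say that \emph{$\Perf(X)$ lifts to $R$} if there are a smooth and proper $E_1$-algebra $\Lambda$ over $R$ and an $A$-linear equivalence
\[
\Perf(\Lambda\otimes_RA)\simeq \Perf(X).
\]
Toric varieties lift to the sphere already as schemes (see \cite{BH}). This is exceptional, since a commutative lift imposes a structure close to a lift of Frobenius \cite{Sz}. For a Calabi--Yau variety one should look for noncommutative lifts, and mirror symmetry indicates what to expect. Floer theory over the sphere requires additional tangential data, whereas it is expected to exist over complex bordism without such data (see \cite{AB}, \cite{PS}). Thus the derived category of a Calabi--Yau variety should lift to $\MU$, but need not lift to $\Sph$.

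Our first result confirms the first half of this expectation when the Hodge cohomology is torsion free. No prime is inverted (see Section~\ref{sec:CY}).

\begin{Theorem}\label{main1}
Suppose that $A=\pi_0R$ is a noetherian domain of characteristic zero, and that $\pi_*R$ is a polynomial ring over $A$ on generators of positive even degree, finitely many in each degree. Let $X$ be a smooth proper $A$-scheme of relative dimension $n$ such that $\Omega^n_{X/A}\simeq\OO_X$ and all $H^q(X,\Omega^r_{X/A})$ are torsion free. Then $\Perf(X)$ lifts to $R$.
\end{Theorem}

For a perfect field $k$ of characteristic $p$ we write $W=W(k)$, and we denote by $\Sph_W$ the spherical Witt vectors. Theorem~\ref{main1} applies to $\MU[1/N]$, to $\ku[1/N]$, to $\MU\otimes\Sph_W$, and to the connective covers of Morava $E$-theories. We actually lift the structure sheaf of $X$ to a system of $E_1$-algebras on an affine cover, and we show that every such lift over a Postnikov truncation of $R$ extends to $R$.

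Next we turn to the sphere. In dimension $n<p$ there is no room for an obstruction, and $\Perf(X)$ lifts to $\Sph_W$ for every smooth proper $X$ (Proposition~\ref{sphere}). We give a complete answer for hypersurfaces of any degree in the next range, $p\le n\le 2p-2$. Let $\varphi$ be the endomorphism of a polynomial ring over $W$ which is the Frobenius on $W$ and raises each variable to the $p$-th power. Put
\[
\delta(f)=\frac{\varphi(f)-f^p}{p}.
\]
We prove (see Section~\ref{sec:hyp}):

\begin{Theorem}\label{main2}
Let $X\subset\PP^{n+1}_W$ be a smooth hypersurface with equation $f$, and suppose that $p\le n\le 2p-2$. Then $\Perf(X)$ lifts to $\Sph_W$ if and only if
\[
\delta(f)\in\Bigl(p,\ f,\ \frac{\partial f}{\partial x_0},\ldots,\frac{\partial f}{\partial x_{n+1}}\Bigr).
\]
If this condition fails, the derived category of $X$ is not the base change of any presentable $\Sph_W$-linear stable $\infty$-category.
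\end{Theorem}

This gives the second half of the expectation above.

\begin{Corollary}\label{main3}
Let $p$ be odd and let $p\le n\le 2p-3$. The category of perfect complexes on the Calabi--Yau hypersurface
\[
x_0^{n+2}+\cdots+x_{n+1}^{n+2}+p\,x_0\cdots x_{n+1}=0
\]
over $\ZZ_p$ lifts to $\MU\otimes\Sph_p$, but not to the $p$-complete sphere $\Sph_p$. For the Fermat hypersurface, which has the same special fiber, it lifts to $\Sph_p$.
\end{Corollary}

The first case is a quintic threefold over $\ZZ_3$. In particular, the bound $n<p$ is sharp for every odd $p$, even among Calabi--Yau varieties with free Hodge cohomology.

Let us compare the proofs with earlier work. The obstructions in Theorem~\ref{main1} lie in Hochschild cohomology groups of odd degree. These groups need not vanish, but they are torsion free, so the obstructions can be computed rationally. There we need the derived form of the Bogomolov--Tian--Todorov theorem for noncommutative deformations, formulated by Katzarkov--Kontsevich--Pantev \cite{KKP} and proved by Iwanari \cite{Iw}, \cite{Iw2}. We prove the version for systems of algebras that we use. As in \cite{Iw}, the inputs are the rigidity of periodic cyclic homology and Hodge-to-de Rham degeneration. We combine them with the $T^1$-lifting argument of Ran and Kawamata \cite{Ran}, \cite{Kaw}. (For the analogous problem of lifting from $k$ to $W$, see \cite{BT}.) A separate point is the existence of a compact generator, which is not formal for a noncommutative structure sheaf. We obtain it by showing that the lift can be kept commutative on each member of the cover.

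The local input for Theorem~\ref{main2} extends the classical fact that the mod $p$ Moore spectrum has no $A_p$-structure (see \cite{An}): the corresponding obstruction for the quotient by $f$ is $\delta(f)$. The global input is a characteristic $p$ form of the description of Yukawa couplings by the Jacobian ring \cite{CG}. The resulting class lies in $H^p(X_k,\wedge^pT_{X_k})$. Petrov \cite{Pe} attaches a class in the same group to the Sen operator; we do not compare the two. We also do not treat torsion in Theorem~\ref{main1}, or dimensions $n>2p-2$ in Theorem~\ref{main2}.

\section{Lifts and Hochschild complex}\label{sec:lifts}

In this section we set up the obstruction theory for lifting a structure sheaf.

\vspace{2mm}

{\it Convention.} An algebra is an $E_1$-algebra. Tensor products, limits and mapping objects are derived. For a spectrum $M$ we put $H^j(M)=\pi_{-j}M$. A module is free if it is a sum of shifts of the ring. A \emph{thickening} of a commutative ring $A$ is a connective $E_\infty$-ring $B$ with an isomorphism $\pi_0B\simeq A$. By Nakayama's lemma we mean the following two facts. A $B$-module $M$ with $M\otimes_BA=0$ is zero, provided that $M$ is bounded below or $B$ is truncated. A bounded below module over a connective algebra $\Lambda$ is perfect if its base change to $\pi_0\Lambda$ is perfect \cite[2.7.3.2]{SAG}.

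\subsection{}\label{setup}
Let $X$ be a smooth proper scheme of relative dimension $n$ over a noetherian ring $A$. Fix an affine open cover $U_1,\ldots,U_l$ together with \'etale maps $U_i\to\mathbb{A}^n_A$. Let $\mathcal{I}$ be the poset of nonempty subsets of $\{1,\ldots,l\}$, put $U_I=\bigcap_{i\in I}U_i$, and let $\OO$ denote the diagram $I\mapsto\OO(U_I)$.

\begin{Definition}
Let $B$ be a thickening of $A$. A \emph{lift} of $\OO$ to $B$ is a functor $\cA$ from $\mathcal{I}$ to connective $B$-algebras, together with an equivalence $\cA\otimes_BA\simeq\OO$. We denote by $\Lift(B)$ the space of lifts. A lift is \emph{locally commutative} if each $\cA(i)$, $1\le i\le l$, is the underlying algebra of an $E_\infty$-algebra over $B$.
\end{Definition}

Each single ring $\OO(U_i)$ has a \emph{standard lift} $\cS_i(B)$. It is the \'etale $E_\infty$-algebra over $B\otimes\Sigma^\infty_+\mathbb{N}^n$ determined by $U_i\to\mathbb{A}^n_A$ \cite[7.5.0.6]{HA}. Its formation commutes with base change.

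Let $\cA$ be a lift. By Nakayama's lemma,
\begin{equation}\label{epi}
\cA(I')\otimes_{\cA(I)}\cA(I'')\simeq\cA(I'\cup I'')\qquad\text{for } I\subset I'\cap I''.
\end{equation}
Moreover $\cA(I')$ is flat over $\cA(I)$, since its base change to $\pi_0\cA(I)=\OO(U_I)$ is the flat module $\OO(U_{I'})$.

\subsection{}
Put $\cA^e=\cA\otimes_B\cA^{op}$ and let $J$ be the fiber of the multiplication $\cA^e\to\cA$. For a $B$-module $N$ we set
\[
C^\bullet(\cA;N)=\RHom_{\cA^e}(\cA,\cA\otimes_BN),\qquad
\TT(\cA;N)=\RHom_{\cA^e}(J,\cA\otimes_BN),
\]
where the maps are taken in diagrams of bimodules. We omit $N$ when $N=B$. With $R\Gamma=\lim_{I\in\mathcal{I}}$ there is a fiber sequence
\begin{equation}\label{CT}
C^\bullet(\cA;N)\to R\Gamma(\cA\otimes_BN)\to\TT(\cA;N).
\end{equation}
For $\cA=\OO$ the first map has a section, given by multiplication by functions.

By \eqref{epi} the diagrams of bimodules $\cA$ and $J$ are compatible with extension of scalars along $\cA^e(I)\to\cA^e(I')$. Hence $\TT(\cA;N)=\lim_I\TT_I(\cA;N)$, where $\TT_I$ is formed from the single algebra $\cA(I)$, and likewise for $C^\bullet$. Each $\cA(I)$ is a perfect bimodule by Nakayama's lemma. Therefore $\TT(\cA;N)=\TT(\cA)\otimes_BN$, and both $\TT(\cA)$ and $C^\bullet(\cA)$ commute with base change.

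We write $\TT=\TT(\OO)$ and $\TT_I=\TT_I(\OO)$. Let $M$ be a discrete $A$-module. The Hochschild--Kostant--Rosenberg theorem gives
\[
H^j(\TT_I\otimes_AM)=\Gamma(U_I,\wedge^{j+1}T_X)\otimes_AM\qquad(j\ge0),
\]
and these groups vanish for $j<0$. Thus there is a spectral sequence
\begin{equation}\label{ss}
H^q(X,\wedge^rT_X\otimes_AM)\Rightarrow H^{q+r-1}(\TT\otimes_AM)\qquad(r\ge1).
\end{equation}

\subsection{}\label{obs}
The symmetric monoidal $\infty$-category of connective modules takes cartesian squares of thickenings to cartesian squares, and takes the Postnikov tower of a thickening to a limit diagram \cite[16.2.0.2, 19.2.1.5]{SAG}. Consequently $\Lift$ preserves such squares, and $\Lift(B)=\lim_m\Lift(\tau_{\le m}B)$.

\begin{Lemma}\label{tangent}
Let $\cA\in\Lift(B)$ and let $N$ be a $1$-connective $B$-module. The fiber of $\Lift(B\oplus N)\to\Lift(B)$ over $\cA$ is $\Omega^\infty(\TT(\cA;N)[1])$, naturally in $N$.
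\end{Lemma}

\begin{proof}
We have $B\oplus N=B\times_{B\oplus N[1]}B$. So the fiber is the space of automorphisms of $\cA\otimes_B(B\oplus N[1])$ lying over the identity of $\cA$. Every endomorphism over the identity is invertible by Nakayama's lemma. By adjunction these endomorphisms are the $B$-algebra sections of $\cA\oplus(\cA\otimes_BN)[1]\to\cA$. Such sections are bimodule maps $J\to(\cA\otimes_BN)[1]$, by \cite[7.3.5.1]{HA} applied to $\mathcal{I}$-diagrams of $B$-modules.
\end{proof}

Let $B'$ be an $m$-truncated thickening with $m\ge1$. Put $B=\tau_{\le m-1}B'$ and $M=\pi_mB'$. There is a cartesian square over $A$, functorial in $B'$ \cite[7.4.1]{HA}:
\begin{equation}\label{postnikov}
\begin{CD}
B' @>>> A\\
@VVV @VV{0}V\\
B @>{\theta}>> A\oplus M[m+1].
\end{CD}
\end{equation}
For $\cA\in\Lift(B)$, Lemma~\ref{tangent} attaches to the base change $\theta^*\cA$ a class
\[
o(\cA)\in H^{m+2}(\TT(\OO;M)).
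\]
The lift $\cA$ extends to $B'$ if and only if $o(\cA)=0$. In that case the equivalence classes of extensions form a torsor under $H^{m+1}(\TT(\OO;M))$. The class and the torsor structure are compatible with change of $B'$ and with restriction to a single index $I$.

\begin{Remark}\label{general}
Section~\ref{obs} uses neither smoothness nor flatness. It applies to any diagram of connective algebras, and the base may itself be a diagram of thickenings. We use this in Section~\ref{sec:hyp}.
\end{Remark}

\section{Compact generators}

For a lift $\cA$ to $B$ we define its derived category by
\[
D(\cA)=\lim_{I\in\mathcal{I}}\Mod(\cA(I)),
\]
where $\Mod$ denotes right modules. Thus $D(\OO)$ is the derived category $D(X)$ of quasi-coherent complexes. Base change of presentable categories along $B\to B_1$ is given by passing to $B_1$-module objects, so it commutes with limits. Hence $D(\cA)\otimes_BB_1\simeq D(\cA\otimes_BB_1)$. The goal of this section is the following.

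\begin{Proposition}\label{generator}
If $\OO$ has a locally commutative lift $\cA$ to $R$, then $D(\cA)$ has a compact generator whose endomorphism algebra is smooth and proper over $R$. In particular, $\Perf(X)$ lifts to $R$.
\end{Proposition}

\subsection{}
Let $j_I^*:D(\cA)\to\Mod(\cA(I))$ be the projection. By \eqref{epi} the formula
\[
(j_{I*}N)(I')=N\otimes_{\cA(I)}\cA(I\cup I')
\]
defines a colimit preserving functor in the opposite direction.

\begin{Lemma}\label{cech}
The functor $j_{I*}$ is fully faithful and right adjoint to $j_I^*$. The natural map $\mathrm{id}\to\lim_Ij_{I*}j_I^*$ is an equivalence.
\end{Lemma}

\begin{proof}
A cube whose edges in one direction are equivalences is cartesian. For $E\in D(\cA)$ and fixed $I'$, this applies to the cube $I\mapsto E(I\cup I')$ and proves the second assertion. In the same way $N\simeq\lim_{I'}(j_{I*}N)(I')$. Hence
\[
\Map(E,j_{I*}N)\simeq\lim_{I'}\Map_{\cA(I)}\bigl(E(I),(j_{I*}N)(I')\bigr)\simeq\Map_{\cA(I)}(E(I),N).
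\]
Finally, $j_I^*j_{I*}N\simeq N$.
\end{proof}

Since $\mathcal{I}$ is finite, an object of $D(\cA)$ is compact if and only if all its components are perfect.

\subsection{}
{\it Proof of Proposition~\ref{generator}.}
We construct a generator by the induction of Bondal and Van den Bergh \cite{BV}. Let $D_s$ be the limit of $\Mod(\cA(I))$ over nonempty $I\subset\{1,\ldots,s\}$. The category $D_1$ is generated by $\cA(1)$. For $s>1$ we have
\[
D_s=D_{s-1}\times_{D'}\Mod(\cA(s)),\qquad D'=\lim_{\emptyset\ne I\subset\{1,\ldots,s-1\}}\Mod(\cA(I\cup\{s\})).
\]
The restriction $\Mod(\cA(s))\to D'$ has a right adjoint given by the limit of the components. It preserves colimits, and it is fully faithful by the argument of Lemma~\ref{cech}. By flatness, the kernel of the restriction consists of the modules whose homotopy groups are supported on $Z=U_s\setminus(U_1\cup\cdots\cup U_{s-1})$. Let $g_1,\ldots,g_r$ define $Z$. Since $\cA(s)$ is an $E_\infty$-ring, we may form the tensor product $L$ of the cofibers of the $g_j$, and this compact object generates the kernel.

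Let $G$ be a compact generator of $D_{s-1}$. By the Thomason--Neeman localization theorem \cite[Theorem 2.1]{Ne}, the image of $G\oplus G[1]$ in $D'$ is the restriction of a perfect $\cA(s)$-module $G'$. We obtain compact objects $\tilde{G}=(G\oplus G[1],G')$ and $\tilde{L}=(0,L)$ of $D_s$. Suppose that $E\in D_s$ is right orthogonal to both. Orthogonality to $\tilde{L}$ says that $E(s)$ lies in the image of $D'$ under the right adjoint. Hence $\RHom(\tilde{G},E)=\RHom(G\oplus G[1],E|_{D_{s-1}})$. It follows that $E|_{D_{s-1}}=0$, and then $E(s)=0$. Thus $\tilde{G}\oplus\tilde{L}$ generates $D_s$.

Now let $G$ be a compact generator of $D(\cA)$ and put $\Lambda=\End(G)$. Then $\Mod(\Lambda\otimes_RA)\simeq D(X)$. The $R$-module $\Lambda=\lim_I\End(G(I))$ is bounded below. Its base change to $A$ is the endomorphism complex of a perfect complex on $X$, which is perfect over $A$. So $\Lambda$ is proper by Nakayama's lemma.

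Smoothness means that the identity is compact among colimit preserving $R$-linear endofunctors $\Phi$ of $D(\cA)$. By Lemma~\ref{cech}, $\Map(\mathrm{id},\Phi)$ is a finite limit of the spaces
\[
\Map(\mathrm{id},\,j_{I'*}j_{I'}^*\Phi j_{I*}j_I^*)\simeq\Map(j_{I'}^*j_{I*},\,j_{I'}^*\Phi j_{I*}).
\]
The functor $j_{I'}^*j_{I*}$ is given by the module $\cA(I\cup I')$ over $\cA(I)^{op}\otimes_R\cA(I')$. Its base change to $A$ is the structure sheaf of the diagonal of $X$ restricted to $U_I\times U_{I'}$, which is perfect. So the module is perfect by Nakayama's lemma, and $\Map(\mathrm{id},\Phi)$ preserves filtered colimits in $\Phi$.
\qed

\section{Hodge-to-de Rham degeneration and unobstructedness}\label{sec:CY}

In this section we prove Theorem~\ref{main1}. We begin over a field.

\subsection{}
\begin{Proposition}\label{free}
Let $X$ be smooth and proper of dimension $n$ over a field $K$ of characteristic zero, with $\Omega^n_X\simeq\OO_X$. Let $B$ be a finite dimensional graded commutative $K$-algebra in nonnegative degrees with $B_0=K$, regarded as a thickening of $K$. Then $\TT(\cA)$ is a free $B$-module for every $\cA\in\Lift(B)$.
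\end{Proposition}

\begin{proof}
Let $C_\bullet(\cA/B)$ be the limit over $I$ of the Hochschild chain complexes of $\cA(I)$ relative to $B$. It carries a circle action, and we denote its Tate construction by $HP(\cA/B)$. We use the same notation relative to $K$. Put
\[
b=\dim_KB,\qquad h=\dim_K\pi_*C_\bullet(\OO/K).
\]
By the Hochschild--Kostant--Rosenberg theorem and Hodge-to-de Rham degeneration, $\pi_0HP(\OO/K)\oplus\pi_1HP(\OO/K)$ has dimension $h$ (see \cite{We}).

Goodwillie's theorem \cite[IV.2.1]{Go} says that a map of connective dg algebras over $K$ which is bijective on $\pi_0$ and surjective on $\pi_1$ induces an isomorphism on periodic cyclic homology. Hence $HP(\cA/K)\simeq HP(\OO/K)$. Consider the equivariant $B$-linear map
\[
B\otimes_KC_\bullet(\cA/K)\to C_\bullet(\cA/B).
\]
Its base change along $B\to K$ is $C_\bullet(\cA/K)\to C_\bullet(\OO/K)$. The $B$-module $B$ has a filtration of length $b$ whose quotients are shifts of $K$. Filtering both sides accordingly, we get
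\[
HP(\cA/B)\simeq B\otimes_KHP(\OO/K).
\]
By the Tate spectral sequence, $\dim_K\pi_*C_\bullet(\cA/B)\ge bh$. On the other hand, the same filtration exhibits $C_\bullet(\cA/B)$ as an iterated extension of $b$ shifts of $C_\bullet(\OO/K)$. So all the connecting maps vanish, and
\begin{equation}\label{onto}
\pi_*C_\bullet(\cA/B)\to\pi_*C_\bullet(\OO/K)\quad\text{is surjective.}
\end{equation}

In particular, a volume form in $H^0(X,\Omega_X^n)=\pi_nC_\bullet(\OO/K)$ lifts to $\pi_nC_\bullet(\cA/B)$. Cap product with a lift gives a $B$-linear map
\[
C^\bullet(\cA)\to C_\bullet(\cA/B)[-n].
\]
After base change to $K$ it induces the contraction isomorphisms $\wedge^rT_X\simeq\Omega_X^{n-r}$ on each $U_I$. It is therefore an equivalence by Nakayama's lemma. By \eqref{onto}, every class in $H^*(C^\bullet(\OO))$ lifts to $C^\bullet(\cA)$.

Choose a homogeneous basis of $H^*(C^\bullet(\OO))$ of which a subset maps bijectively to a basis of $H^*(X,\OO_X)$, and lift it. By Nakayama's lemma $C^\bullet(\cA)$ is free on the lifted basis, and the summand spanned by the subset maps equivalently to $R\Gamma(\cA)$. By \eqref{CT}, $\TT(\cA)[-1]$ is equivalent to the complementary summand.
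\end{proof}

\subsection{}
We now take $R$, $A$ and $X$ as in Theorem~\ref{main1}. Let $K$ be the fraction field of $A$. A subscript $K$ denotes localization at $A\setminus\{0\}$.

\begin{Lemma}\label{torsionfree}
The $A$-modules $H^j(\TT)$ are torsion free, and the edge maps $H^j(\TT)\to H^0(X,\wedge^{j+1}T_X)$ are surjective for $j\ge0$.
\end{Lemma}

\begin{proof}
Take $M=A$ in \eqref{ss}. The initial terms are torsion free, because $\wedge^rT_X\simeq\Omega_{X/A}^{n-r}$. The spectral sequence degenerates over $K$ by the Hochschild--Kostant--Rosenberg decomposition in characteristic zero \cite{Ye}. By induction on the page, it degenerates over $A$.
\end{proof}

The $E_\infty$-ring $R_K$ admits a $K$-algebra structure. Indeed, a transcendence basis of $K$ gives a map to $R_K$ from a purely transcendental extension of $\QQ$, and $K$ is ind-\'etale over that field. Since polynomial rings on even generators are free $E_\infty$-algebras over $K$, we may identify $R_K$ with the graded polynomial ring $K[\mathbf{x}]=\pi_*R_K$.

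Fix an even integer $m\ge2$, and put $M=\pi_mR$, a finite free $A$-module. Let $\Omega$ be the module of K\"ahler differentials of $K[\mathbf{x}]$ over $K$, graded so that $d$ preserves degrees. Put
\[
B'=\tau_{\le m}K[\mathbf{x}],\quad B=\tau_{\le m-1}K[\mathbf{x}],\quad \Omega'=\Omega/\Omega_{>m},\quad\Omega''=\Omega/\Omega_{\ge m}.
\]
As $\Omega$ lies in positive degrees, $\Omega'$ is a $B$-module. We have a map of $m$-truncated $K$-algebras
\[
u':B'\to B\oplus\Omega',\qquad b\mapsto(b,db).
\]
Its $(m-1)$-truncation is a section $u:B\to B\oplus\Omega''$ of the projection. On $\pi_m$ it is $d:M_K\to\Omega_m$, which is injective because $K$ has characteristic zero.

\begin{Claim}\label{extend}
Every $\cA\in\Lift(\tau_{\le m-1}R)$ extends to $\tau_{\le m}R$.
\end{Claim}

\begin{proof}
By Lemma~\ref{torsionfree} it is enough to show that $o(\cA_K)=0$. By functoriality of \eqref{postnikov}, the injection
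\[
H^{m+2}(\TT_K)\otimes_KM_K\to H^{m+2}(\TT_K)\otimes_K\Omega_m
\]
takes $o(\cA_K)$ to the obstruction to extending $u^*\cA_K$ from $B\oplus\Omega''$ to $B\oplus\Omega'$. By Lemma~\ref{tangent}, $u^*\cA_K$ is given by a class in $H^1(\TT(\cA_K)\otimes_B\Omega'')$. This class comes from $H^1(\TT(\cA_K)\otimes_B\Omega')$, since $\Omega'\to\Omega''$ is surjective and $\TT(\cA_K)$ is free by Proposition~\ref{free}. So the obstruction vanishes.
\end{proof}

\begin{Claim}\label{standard}
Let $\cA\in\Lift(\tau_{\le m-1}R)$, and suppose given equivalences of lifts $\phi_i:\cA(i)\simeq\cS_i(\tau_{\le m-1}R)$ for all $i$. Then there is an extension $\cA'$ of $\cA$ to $\tau_{\le m}R$ for which every $\phi_i$ extends to an equivalence $\cA'(i)\simeq\cS_i(\tau_{\le m}R)$.
\end{Claim}

\begin{proof}
Choose any extension $\cA'$. Through $\phi_i$, the algebra $\cA'(i)$ differs from the standard extension by an element
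\[
s_i\in H^{m+1}(\TT_i\otimes_AM)=\Gamma(U_i,\wedge^{m+2}T_X)\otimes_AM.
\]
It suffices to prove that the $s_i$ agree on the overlaps. For then, by Lemma~\ref{torsionfree}, they come from a class $s\in H^{m+1}(\TT\otimes_AM)$, and we change $\cA'$ by $-s$. Since $X$ is flat over $A$, agreement may be checked over $K$.

By Lemma~\ref{tangent}, the lift $u'^*\cA'_K$ defines a class $\kappa\in H^1(\TT(\cA_K)\otimes_B\Omega')$. For each $I$, let $\kappa_I$ be its restriction to $U_I$, and let
\[
\iota_I:H^{m+1}(\TT_I\otimes_AM_K)\to H^1(\TT_I(\cA_K)\otimes_B\Omega')
\]
be the map induced by $M_K[m]\stackrel{d}{\to}\Omega_m[m]\subset\Omega'$. The maps $\iota_I$ commute with restriction.

The standard lift $\cS_i(B')$ is the constant lift $\OO(U_i)_K\otimes_KB'$. Its class is zero, since $u'$ is a map of $K$-algebras. Base change along $u'$ respects the torsor structures. Therefore $\kappa_i=\iota_i(s_i)$, and for $I=\{i,j\}$ we get
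\[
\iota_I(s_i|_{U_I})=\kappa_I=\iota_I(s_j|_{U_I}).
\]
It remains to see that $\iota_I$ is injective. By \eqref{epi} and flatness, $\Mod(\cA(I))$ is the quotient of $\Mod(\cA(i))$ by the modules whose homotopy groups vanish on $U_I$. The algebra $\cA(I)$ is the endomorphism algebra of $\cA(i)$ in this quotient. Hence $\phi_i$ identifies $\cA_K(I)$ with the constant lift, and
\[
\TT_I(\cA_K)\otimes_B\Omega'\simeq(\TT_I)_K\otimes_K\Omega'.
\]
Thus $\iota_I$ is injective, because $M_K[m]\to\Omega'$ is.
\end{proof}

{\it Proof of Theorem~\ref{main1}.}
Starting from $\OO$, we apply Claim~\ref{standard} for $m=2,4,\ldots$ and pass to the limit. We obtain a lift $\cA$ to $R$ with $\cA(i)\simeq\cS_i(R)$ for all $i$. It is locally commutative, so Proposition~\ref{generator} applies.
\qed

\section{The obstruction over the sphere spectrum}

Let $k$ be a perfect field of characteristic $p$. The $E_\infty$-ring $\Sph_W$ satisfies $\pi_*\Sph_W=W\otimes\pi_*\Sph$ \cite[5.2.7]{Ell}. Recall that $\pi_m\Sph_W=0$ for $0<m<2p-3$ and for $2p-3<m<4p-6$. We fix a generator of $\pi_{2p-3}\Sph_p\simeq\FF_p$, so that $\pi_{2p-3}\Sph_W=k$.

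Let $X$ be smooth and proper over $W$ of relative dimension $n$. We denote by
\[
o(X)\in H^{2p-1}(\TT\otimes_Wk)
\]
the obstruction to lifting $\OO$ to $\tau_{\le 2p-3}\Sph_W$. In low dimensions this class decides the lifting problem for the category as well as for the sheaf.

\begin{Proposition}\label{sphere}
Suppose that $n\le2p-2$. The following are equivalent:
\begin{enumerate}
\item $o(X)=0$;
\item $\Perf(X)$ lifts to $\Sph_W$;
\item there are a presentable $\Sph_W$-linear stable $\infty$-category $\mathcal{C}$ and a $W$-linear equivalence $\mathcal{C}\otimes_{\Sph_W}W\simeq D(X)$.
\end{enumerate}
They always hold if $n<p$.
\end{Proposition}

\begin{proof}
By \eqref{ss}, $H^j(\TT\otimes_WM)=0$ for $j\ge2n$ and every discrete $M$. This gives the last assertion.

Assume (1). The further obstructions lie in $H^{m+2}(\TT\otimes_W\pi_m\Sph_W)$ with $m+2\ge4p-4\ge2n$, so $\OO$ lifts to $\Sph_W$. For $m\ge2p-3$ we have $\wedge^{m+2}T_X=0$, and hence $H^{m+1}(\TT_i\otimes_W\pi_m\Sph_W)=0$. By induction on the Postnikov tower, the lift is standard on each $U_i$. Proposition~\ref{generator} gives (2). Clearly (2) implies (3).

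Assume (3). Put $B=W\oplus k[2p-2]$, and let $\theta,0:W\to B$ be the two maps in \eqref{postnikov}. Their composites with $\Sph_W\to W$ are homotopic over $W$. So $\mathcal{C}$ yields a $B$-linear equivalence
\[
\Phi:D(0^*\OO)\simeq D(\theta^*\OO)
\]
whose base change to $W$ is equivalent to the identity of $D(X)$.

Let $E$ be the image under $\Phi$ of the free module $0^*\OO$. Then $E\otimes_BW\simeq\OO_X$. The obstruction to lifting the section $1$ to $E$ lies in $H^{2p-1}(X_k,\OO)$, which is zero since $n<2p-1$. A lift of this section is an equivalence $\theta^*\OO\simeq E$ by Nakayama's lemma.

Again by Nakayama's lemma, an object is killed by $j_I^*$ if and only if its base change to $W$ is. So $\Phi$ preserves the kernels of the $j_I^*$. By Lemma~\ref{cech} it induces compatible equivalences of the module categories over all $U_I$. Taking endomorphisms of the free modules gives an equivalence $0^*\OO\simeq\theta^*\OO$ of diagrams of $B$-algebras. On $\pi_0=\OO(U_I)$ it is conjugation by a unit, hence the identity. Since $\OO$ is discrete, it is an equivalence of lifts, and $o(X)=0$.
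\end{proof}

\section{Jacobian criterion for hypersurfaces}\label{sec:hyp}

In this section we compute $o(X)$ for a hypersurface. We first find the obstruction relative to the ambient space, and then take its image in the Hochschild cohomology of $X_k$.

\subsection{}\label{local}
Let $\cP$ be a flat $E_\infty$-algebra over $\Sph_p$ and put $P=\pi_0\cP$. Let $f\in P$ be a nonzerodivisor, and put $Q=P/(f)$. By Remark~\ref{general}, the obstruction to lifting the $P$-algebra $Q$ to an algebra over $\tau_{\le2p-3}\cP$ is a class
\[
o(Q/\cP)\in H^{2p-1}(\TT(Q/P;P/p)),
\]
where the notation indicates that bimodules are taken relative to $P$.

The Hochschild homology of $Q$ over $P$ is the divided power algebra on the free module $(f)/(f^2)$ placed in degree $2$. Dually, the Hochschild cohomology is the symmetric algebra on the normal module. The coefficient module $Q\otimes_PP/p$ has homotopy only in degrees $0$ and $1$. Hence
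\[
H^{2p-1}(\TT(Q/P;P/p))=\Hom_Q\bigl(\Gamma^p_Q((f)/(f^2)),\,P/(p,f)\bigr).
\]
Let $e(f)\in P/(p,f)$ be the value of $o(Q/\cP)$ on the divided power $\gamma_p(f)$. For a unit $v$ we have $e(vf)=v^pe(f)$. The element $e(f)$ is compatible with every map $\cP\to\cP'$ under which $f$ remains a nonzerodivisor.

\begin{Lemma}\label{moore}
For $\cP=\Sph_p$, the element $c=e(p)\in\FF_p$ is nonzero.
\end{Lemma}

\begin{proof}
This is a form of the classical fact on Moore spectra mentioned in the Introduction; we include an argument. Put $S=\tau_{\le2p-3}\Sph_p$. The cofiber of $\Sph_p\to S$ is $(2p-1)$-connective, so the fiber of $\THH(S/\Sph_p)\to S$ is $2p$-connective. Thus, for connective $S$-algebras, $\THH(-/\Sph_p)$ and $\THH(-/S)$ have the same homotopy groups in degrees at most $2p-1$. B\"okstedt's computations (see \cite{KN}) give
\[
\pi_{2p-1}\THH(\ZZ_p/S)=\ZZ/p,\qquad\pi_{2p-1}\THH(\FF_p/S)=0.
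\]
If $c=0$, there is an $S$-algebra $\Lambda$ with $\Lambda\otimes_S\ZZ_p\simeq\FF_p$. Then
\[
\THH(\FF_p/S)\simeq\THH(\Lambda/S)\otimes_S\THH(\ZZ_p/S)\simeq\THH(\FF_p/\ZZ_p)\otimes_{\ZZ_p}\THH(\ZZ_p/S).
\]
By the K\"unneth formula, $\pi_{2p-1}$ of the right-hand side contains $\ZZ/p$. This is a contradiction.
\end{proof}

\begin{Proposition}\label{delta}
Let $\cP=\Sph_W\otimes\Sigma^\infty_+\mathbb{N}^r$, so that $P=W[t_1,\ldots,t_r]$. Suppose that $f\in P$ is nonzero modulo $p$ and that $P/(p,f)$ is reduced. Then $e(f)=c\,\delta(f)$ in $P/(p,f)$.
\end{Proposition}

\begin{proof}
Adjoin one more variable $s$ and put $F=f+ps$. Then
\[
P[s]/(p,F)=(P/(p,f))[s],\qquad\delta(F)\equiv\delta(f)+s^p\pmod p.
\]
It suffices to show that $e(F)=c\,\delta(F)$, because we can then put $s=0$. The ring $(P/(p,f))[s]$ is reduced and of finite type over $k$, and $\delta(F)$ is a nonzerodivisor in it. So it is enough to compare values at the $\bar{k}$-points $a$ with $\delta(F)(a)\ne0$.

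There is a map of $E_\infty$-algebras $\cP\otimes\Sigma^\infty_+\mathbb{N}\to\Sph_{W(\bar{k})}$ over $\Sph_W$ which sends the variables to the Teichm\"uller lifts of the coordinates of $a$. This follows from functoriality of spherical Witt vectors, since those of $\FF_p[t^{1/p^\infty}]$ are the $p$-completion of $\Sigma^\infty_+\mathbb{N}[1/p]$. On $\pi_0$ this map commutes with $\varphi$, and hence with $\delta$. It sends $F$ to $pv$ for some $v\in W(\bar{k})$, and
\[
\delta(F)(a)\equiv\delta(pv)=\varphi(v)-p^{p-1}v^p\equiv v^p\pmod p.
\]
Thus $v$ is a unit, and $e(F)(a)=e(pv)=c\,v^p=c\,\delta(F)(a)$ in $\bar{k}$.
\end{proof}

\subsection{}
Let $X\subset\PP^{n+1}_W$ be as in Theorem~\ref{main2}, and let $d$ be the degree of $f$. We write $Y=X_k$, $\PP=\PP^{n+1}_k$ and $\cN=\OO_Y(d)$. Note that $n\ge2$.

Projective space has a flat $E_\infty$-lift to $\Sph_W$, glued from the monoid algebras of its standard charts \cite[5.4.1]{SAG}. We choose the cover of Section~\ref{setup} in the form $U_i=X\cap V_i$, where $V_i$ is an affine open subset of a standard chart. Let $\cP(I)$ be the sections of the lifted structure sheaf over $\bigcap_{i\in I}V_i$. We regard $\OO$ as an algebra over the diagram $\pi_0\cP$.

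Let $\TT_{rel}$ be the complex $\TT$ of the diagram $\OO_Y$ relative to $\OO_{\PP}$. By Section~\ref{local}, its cohomology sheaves are $\cN^j$ in degree $2j-1$ for $j\ge1$. Since $H^q(Y,\cN^j)=0$ for $q>0$ and $j\ge1$, we have
\[
H^{2j-1}(\TT_{rel})=H^0(Y,\cN^j).
\]
On a standard chart the equation of $X$ is $f/x_i^d$, and $\delta(f/x_i^d)=\delta(f)/x_i^{pd}$. By Proposition~\ref{delta}, the obstruction to lifting $\OO$ to an algebra over $\tau_{\le2p-3}\cP$ is therefore
\[
c\,\delta(f)\in H^0(Y,\cN^p).
\]

By the split sequence \eqref{CT}, the sum $\bigoplus_{j\ge1}H^0(Y,\cN^j)$ is the kernel of the ring map $HH^*(Y/\PP)\to H^*(Y,\OO_Y)$. The product on this ideal is multiplication of sections, as one checks on the charts. Restriction of bimodules gives a ring map $HH^*(Y/\PP)\to HH^*(Y)$, and so a multiplicative family of maps
\[
\rho:H^0(Y,\cN^j)\to HH^{2j}(Y)\qquad(j\ge1).
\]
The square \eqref{postnikov} for $\tau_{\le2p-3}\cP$ is the base change of the one for $\tau_{\le2p-3}\Sph_W$. Hence forgetting the $\cP$-algebra structure takes the relative obstruction to $o(X)$. Under the inclusion $H^{2p-1}(\TT\otimes_Wk)\subset HH^{2p}(Y)$ given by \eqref{CT}, we obtain
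\begin{equation}\label{formula}
o(X)=\pm\, c\,\rho(\delta(f)).
\end{equation}

\subsection{}
It remains to determine the kernel of $\rho$.

\begin{Proposition}\label{kernel}
The kernel of $\rho:H^0(Y,\cN^p)\to HH^{2p}(Y)$ is the degree $pd$ part of the ideal of $k[x_0,\ldots,x_{n+1}]/(f)$ generated by the partial derivatives of $f$.
\end{Proposition}

We use Bott's vanishing on projective space, which holds in every characteristic \cite{De}. For $0<q<n+1$, the group $H^q(\PP,\Omega^a_{\PP}(t))$ is zero unless $t=0$ and $a=q$.

\begin{Lemma}\label{vanish}
If $q+r=2p-1$ and $q<r$, then $H^q(Y,\wedge^rT_Y)=0$.
\end{Lemma}

\begin{proof}
We may assume that $r\le n$. Put $a=n-r$, so that $\wedge^rT_Y$ is a twist of $\Omega_Y^a$. We have $a<q$ because $n<2p-1$, and $a+q<n$ because $q<r$. We show by induction on $a\ge0$ that these two inequalities imply $H^q(Y,\Omega^a_Y(t))=0$ for all $t$. By Bott's vanishing, $H^q(\PP,\Omega^a_{\PP}(t))$ and $H^{q+1}(\PP,\Omega^a_{\PP}(t-d))$ are zero. Hence $H^q(Y,\Omega^a_{\PP}(t)|_Y)=0$. This settles the case $a=0$. The general case follows from the exact sequence
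\[
0\to\Omega_Y^{a-1}(t-d)\to\Omega^a_{\PP}(t)|_Y\to\Omega^a_Y(t)\to0
\]
and the induction hypothesis for $(a-1,q+1)$.
\end{proof}

{\it Proof of Proposition~\ref{kernel}.}
Consider the multiplicative local-to-global spectral sequence
\[
E_2^{q,r}=H^q(Y,\wedge^rT_Y)\Rightarrow HH^{q+r}(Y).
\]
Let $\eta\in H^1(Y,T_Y\otimes\cN^{-1})$ be the class of the normal bundle sequence. For $g\in H^0(Y,\cN)$, the element $\rho(g)\in HH^2(Y)$ is, up to sign, the class of the first order deformation $f+\epsilon g=0$. This deformation is locally trivial, and its Kodaira--Spencer class is $\pm g\eta\in E_2^{1,1}$. The space $H^0(Y,\cN^p)$ is spanned by products of $p$ such sections $g$. Hence for every $h\in H^0(Y,\cN^p)$ the class $\rho(h)$ has filtration at least $p$, and its image in $E_\infty^{p,p}$ is represented by $\pm h\eta^p$. By Lemma~\ref{vanish}, no differential hits $E^{p,p}$. Thus $\rho(h)=0$ implies $h\eta^p=0$.

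Up to sign, $h\mapsto h\eta^p$ is the composite of the connecting maps
\[
\partial_q:H^{q-1}(Y,\wedge^{q-1}T_Y\otimes\cN^{p-q+1})\to H^q(Y,\wedge^qT_Y\otimes\cN^{p-q})\qquad(1\le q\le p)
\]
of the exact sequences
\[
0\to\wedge^qT_Y\otimes\cN^{p-q}\to\wedge^qT_{\PP}|_Y\otimes\cN^{p-q}\to\wedge^{q-1}T_Y\otimes\cN^{p-q+1}\to0.
\]
Let $2\le q\le p$. Since $\wedge^qT_{\PP}=\Omega_{\PP}^{n+1-q}(n+2)$, the group $H^{q-1}$ of the middle term lies between
\[
H^{q-1}\bigl(\PP,\Omega_{\PP}^{n+1-q}(n+2+(p-q)d)\bigr)
\quad\text{and}\quad
H^{q}\bigl(\PP,\Omega_{\PP}^{n+1-q}(n+2+(p-q-1)d)\bigr).
\]
Bott's vanishing applies to both, as $q\le p\le n$. The first group is zero because the twist is positive. The second could be nonzero only if $q=p$ and $n+1-q=q$, that is, only if $n=2p-1$. This is excluded. So $\partial_q$ is injective for $q\ge2$, and $h\eta^p=0$ if and only if $\partial_1h=0$.

The kernel of $\partial_1$ is the image of $H^0(Y,T_{\PP}|_Y\otimes\cN^{p-1})$. By the Euler sequence and the vanishing of $H^1(Y,\cN^{p-1})$, it consists of the sums $\sum_ih_i\,\partial f/\partial x_i$. Hence the kernel of $\rho$ is contained in the Jacobian ideal.

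Conversely, the degree $pd$ part of the Jacobian ideal is spanned by products $gh'$ with $g=x_j\,\partial f/\partial x_i$ and $h'\in H^0(Y,\cN^{p-1})$. The deformation $f+\epsilon g=0$ is trivialized by the substitution $x_i\mapsto x_i+\epsilon x_j$. Therefore $\rho(g)=0$, and $\rho(gh')=\rho(g)\rho(h')=0$.
\qed

\vspace{2mm}

{\it Proof of Theorem~\ref{main2}.}
By \eqref{formula}, Lemma~\ref{moore} and Proposition~\ref{kernel}, the class $o(X)$ vanishes if and only if $\delta(f)$ lies in the stated ideal. Now apply Proposition~\ref{sphere}.
\qed

\vspace{2mm}

{\it Proof of Corollary~\ref{main3}.}
Put $f_0=\sum_ix_i^{n+2}$ and $g=x_0\cdots x_{n+1}$. Since $p<n+2<2p$, the degree is prime to $p$. So both hypersurfaces are smooth over $\ZZ_p$, and for both the ideal in Theorem~\ref{main2} is
\[
(p,\ x_0^{n+1},\ldots,x_{n+1}^{n+1}).
\]
The polynomial $\delta(f_0)$ is a polynomial without constant term in the $x_i^{n+2}$, so it lies in this ideal. On the other hand,
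\[
\delta(f_0+pg)\equiv\delta(f_0)+g^p\pmod p,
\]
and $g^p$ does not lie in the ideal because $p\le n$. This proves both assertions about $\Sph_p$. The Hodge cohomology of a smooth hypersurface is free \cite[Th\'eor\`eme 1.5]{De}, so the lift to $\MU\otimes\Sph_p$ exists by Theorem~\ref{main1}.
\qed

\end{document}
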